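\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\title{The cost of permuting cubes by incompressible and Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every permutation of the $n^d$ grid cubes of $\TT^d$, $d\ge2$, agrees outside a set of measure $\eta$ with the time one map of a smooth divergence free field whose Lipschitz norm, integrated in time, is $O(\log(n/\eta))$. For $1<p<\infty$ it is exactly the time one map of a field whose $W^{1,p}$ norm is $O(\log n)$. Both orders are optimal. In even dimensions the fields are Hamiltonian. The same construction approximates every doubly stochastic measure on a closed manifold to accuracy $\epsilon$ at cost $O(\log(1/\epsilon))$.
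\end{abstract}

\maketitle

\section{Introduction}

Permutations of small cubes are the standard finite model for rearrangements of an incompressible fluid. Each of them can be approximated by a smooth incompressible flow. This fact underlies Shnirelman's work on the group of volume preserving diffeomorphisms \cite{Sh} and the approximation theorem of Brenier and Gangbo \cite{BG}. Its Hamiltonian version goes back to Katok's Basic Lemma \cite{Ka}. When the cost of a flow is measured by the size of the velocity $v$, Schiffer and Zizza \cite{SZ} have obtained optimal bounds in dimension $d\ge3$, using $BV$ fields.

This paper deals with the cost $\int\|\nabla v\|_{L^p}\,dt$, which is the one used in the theory of mixing since Bressan \cite{Br}. For $p>1$ the estimates of Crippa and De Lellis \cite{CD} show that a rearrangement at scale $1/n$ can require a cost of order $\log n$. (For $p=1$ mixing can be cheaper, as Bou-Rabee and Cooperman \cite{BC} recently showed.) Flows which mix at this rate are known \cite{ACM,YZ,EZ}, but they do not let one prescribe where each cube goes. Sorting by exchanges of neighbouring cubes does, at a cost which is a power of $n$. The closest result that we know is due to Yao and Zlato\v s \cite{YZ}. They un-mix a planar set which is mixed to scale $\epsilon$, up to a small error, at cost $O(|\log\epsilon|^{2-1/p})$. This is a problem with two destinations instead of $n^d$, and their bound leaves a gap already in that case.

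We determine the order of the cost for arbitrary permutations, in every dimension $d\ge2$ and for every $1<p\le\infty$. Every permutation of the $n^d$ cubes is realized outside a set of measure $\eta$ at Lipschitz cost $O(\log(n/\eta))$ (Theorem \ref{main}), and exactly at $W^{1,p}$ cost $O(\log n)$ when $p<\infty$ (Theorem \ref{exact}). Neither order can be improved (Proposition \ref{lower}). Thus, up to a constant factor, sending every cube to a prescribed place costs no more than mixing. In even dimensions our flows are Hamiltonian, so symplectic rigidity does not change the order of the cost. Theorem \ref{manifold} gives a version on every closed connected Riemannian or symplectic manifold.

The paper is organised as follows. Section 2 contains the definitions and the known results which we use. Section 3 starts with the idea of the construction. We then carry it out, state and prove the theorems, and show that they are optimal. We end with some remarks and an open question.

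\section{Preliminary definitions}

\subsection{Flows and their cost}

Throughout, $d\ge2$. A smooth time dependent vector field on $\TT^d$, or on $\RR^d$ with compact support, is \emph{admissible} if it is divergence free and, when $d$ is even, Hamiltonian for the form $\sum_i dx_{2i-1}\wedge dx_{2i}$. Its \emph{costs} are
\[
c_p(v)=\int_0^1\|\nabla v(t,\cdot)\|_{L^p}\,dt,\qquad 1\le p\le\infty .
\]
They do not change when time is reparametrized or reversed, and they add when flows are concatenated. Conjugation by a dilation of ratio $r$ multiplies $c_p$ by $r^{d/p}$.

An \emph{$n$-permutation} is a map of $\TT^d$ which permutes the $n^d$ grid cubes of side $1/n$ by translations. Maps which agree almost everywhere are identified. For measure preserving bijections $f,g$ put $\delta(f,g)=|\{f\ne g\}|$. Then
\begin{equation}\label{biinv}
\delta(fg,f'g')\le\delta(f,f')+\delta(g,g'),\qquad \delta(f^{-1},g^{-1})=\delta(f,g).
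\end{equation}
A field \emph{realizes $g$ with error $\eta$} if its time one map $X$ satisfies $\delta(X,g)\le\eta$.

Suppose that finitely many compact subsets of the plane move by translations and stay disjoint. Then their motion is induced by an admissible field supported close to them, obtained by cutting off affine Hamiltonians. We call this \emph{sliding}.

\subsubsection{Extension of planar flows}

Call a coordinate plane of $\RR^d$ \emph{allowed} if $d$ is odd, or if it is one of the planes $(x_{2i-1},x_{2i})$. Every coordinate belongs to an allowed plane. Fix such a plane and let $z\in\RR^{d-2}$ denote the other coordinates. Let $H_t$ be a planar Hamiltonian supported in a rectangle $K$, and let $\chi:\RR^{d-2}\to[0,1]$ be smooth with compact support. The \emph{extension} of the planar field with cutoff $\chi$ is the field $\chi(z)(\nabla^\perp H_t,0)$ if $d$ is odd, and the Hamiltonian field of $\chi H_t$ if $d$ is even.

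The extension is admissible and is supported in $K\times\operatorname{supp}\chi$. Since $\nabla\chi=0$ on $\{\chi=1\}$, its flow on $\RR^2\times\{\chi=1\}$ is the planar flow times the identity. By Poincar\'e's inequality its costs are at most $C(K,\chi)$ times the planar costs.

\subsection{Sobolev fields}

\begin{thm}\label{DL}
Let $v\in L^1([0,1];W^{1,p}(\TT^d))$ be divergence free, $1<p<\infty$.
\begin{enumerate}
\item \cite{DL} The field $v$ has an almost everywhere unique measure preserving flow $X_t$. Every bounded weak solution of $\partial_t\rho+\operatorname{div}(\rho v)=0$ which is weakly continuous in time satisfies $\rho_t\circ X_t=\rho_0$.
\item \cite{CD} For every $h\ne0$,
\begin{equation}\label{CDL}
\int_{\TT^d}\log\Big(1+\frac{\dist(X_1(x+h),X_1(x))}{|h|}\Big)dx\le\log2+C_{d,p}\,c_p(v).
\end{equation}
\end{enumerate}
\end{thm}

The form (\ref{CDL}) of the estimate follows by differentiating the integral in time and bounding difference quotients of $v$ by the maximal function of $|\nabla v|$.

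\subsection{Permutations of product sets}

Every permutation of a finite set is a product of two involutions. We also need the following classical fact from switching theory \cite{Be}. Its proof is short, so we recall it.

\begin{lem}\label{benes}
Every permutation $\pi$ of a finite product $Y_1\times\dots\times Y_r$ is a product of $2r-1$ permutations, each of which changes only one coordinate. These coordinates are, in order, $1,2,\dots,r,\dots,2,1$.
\end{lem}

\begin{proof}
Let $y\mapsto y'$ be the projection to $Y'=Y_2\times\dots\times Y_r$. Form a bipartite multigraph on two copies of $Y'$, with one edge from $y'$ to $\pi(y)'$ for each $y$. It is $|Y_1|$-regular, so by K\"onig's theorem it has a proper edge colouring by $Y_1$. If $a$ is the colour of the edge $y$, each arrow in
\[
y\mapsto(a,y')\mapsto(a,\pi(y)')\mapsto\pi(y)
\]
defines a permutation. Apply induction to the middle one, separately for each $a$.
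\end{proof}

\section{Permutations at logarithmic cost}

We first prove two geometric results, one on exchanging two cubes and one on stretching inside a bounded region. Then we combine them with Lemma \ref{benes}.

\subsection{Idea of the construction}

Put a small cube, called a \emph{bead}, at the centre of each grid cube, and ignore the rest of the fluid for the moment. The map
\[
A(x,y,z)=(5x,y/5,z)
\]
shifts the base $5$ digits of the positions, as in Moore's generalized shifts \cite{Mo}. After applying $A$, a flow of bounded cost at the scale of the grid restores the shape of the beads and permutes them in groups of five. This changes one digit in an arbitrary way, so by Lemma \ref{benes} the beads can be permuted in $O(\log n)$ rounds.

The powers of $A$ need unbounded space. Cutting and stacking in every round would damage some of the beads, so we fold the stretched rectangle continuously instead. For this we use a version of the Peano snake of Alberti, Crippa and Mazzucato \cite{ACM}.

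The resulting map $G$ scrambles the fluid between the beads. To repair this, we use $G$ only to bring the two beads of each transposition next to each other. We then exchange them while leaving the rest of the fluid in place, and apply $G^{-1}$. Repeating this for a bounded number of translates of the beads exhausts the cubes; a similar repetition is used in \cite{SZ}. Only the exchanges are discontinuous, and they occur in a bounded number of stages. This is why $\log n$ and $\log(1/\eta)$ are added and not multiplied.

\subsection{Exchanging two cubes}

\begin{defn}
A measure preserving bijection $g$ of $\RR^d$ is \emph{cheap} if there are a compact set $K$ and a constant $C$ with the following property. For every $\eta\in(0,1/2)$, some admissible field supported in $K$ realizes $g$ with error $\eta$ and satisfies
\[
c_\infty\le C\log(1/\eta),\qquad c_p\le Cp\quad(1\le p<\infty).
\]
\end{defn}

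By (\ref{biinv}) the cheap maps form a group. It contains the time one maps of admissible fields, and it is normalized by translations and dilations.

In the next lemma a discontinuity along an arc is removed by pinching the arc to a point. Pinching is used in \cite{ACM} to disconnect sets by Sobolev flows.

\begin{lem}\label{disc}
The map of $\RR^2$ which rotates a disc by $\pi$ and fixes its complement is cheap.
\end{lem}

\begin{proof}
Use the polar angle $\theta$ and $s=r^2/2$, with the convention that a Hamiltonian $H$ generates $\dot\theta=\partial_sH$, $\dot s=-\partial_\theta H$. Note that
\begin{equation}\label{hess}
|\partial_s^i\partial_\theta^jH|\le Cs^{k-i}\ \text{ for } i+j\le2
\quad\Longrightarrow\quad |D^2H|\le C's^{k-1},
\end{equation}
where $D^2H$ is the Cartesian Hessian. We may take the disc to be $\{s<1\}$. Put $y=s-1$ outside it. Fix a smooth function $\kappa$ which is $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$.

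\emph{Step 1.} Let $\phi_t$ be an isotopy of the circle generated by a field $b_t(\theta)$ supported in a proper closed arc $I$. Let $\psi_t$ be the identity on the disc and, on $\{y\ge0\}$, the flow of
\[
H_t=y\,b_t(\theta)\,(1-\kappa(y)).
\]
For small $y\ge0$ we have
\begin{equation}\label{lift}
\psi_t(\theta,y)=\big(\phi_t(\theta),\,y/\phi_t'(\theta)\big).
\end{equation}
We claim that each $\psi_t$ is cheap. For $0<a<1/2$ the Hamiltonian $H^a_t=\kappa(y/a)H_t$ is smooth on the plane. Since $|\dot y|\le Cy$ along $\psi_t$, the flow of $H^a_t$ agrees with $\psi_t$ outside $\{0\le y\le Ca\}$, which has area $O(a)$.

Choose a smooth periodic function $\beta$ with $\beta'=1$ on $I$. Let $P_a$ be the map generated during $0\le t\le1-a$ by
\[
\beta(\theta)\,\kappa\big(s/(1-t)\big)\,\big(1-\kappa(s/4)\big).
\]
Then $P_a(\theta,s)=(\theta,s-1+a)$ on $I\times[1,2]$. By (\ref{hess}) the Hessian of this Hamiltonian is $O(1/s)$, and it is supported in $(1-t)/2\le s\le4$. Hence the flow generating $P_a$ satisfies
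\[
c_\infty\le C\int_a^1\frac{du}u=C\log\frac1a,\qquad
c_p\le C\int_a^1u^{1/p-1}du\le Cp\quad(p\ge2).
\]
The range $p<2$ follows from H\"older's inequality.

The Hamiltonian $H^a_t\circ P_a^{-1}$ is given by the formula for $H^a_t$ with $y=s-a$. On its support $y\ge a/2$, so $s/3\le y\le s$. Also $|\partial_y^i\partial_\theta^jH^a_t|\le Cy^{1-i}$. By (\ref{hess}) its Hessian is bounded independently of $a$. The flow of $H^a_t$ is the conjugate of its flow by $P_a^{-1}$, and the claim follows.

\emph{Step 2.} Let $R_t$ be the rotation by $t$. Take a smooth function $u$ on the circle which is $0$ on one open arc and $1$ on another. For $k$ large and $0\le t\le\pi/k$, the maps $\phi_t(\theta)=\theta+tu(\theta)$ and $\tilde\phi_t=\phi_t^{-1}R_t$ form isotopies supported in proper closed arcs. Let $\psi_t,\tilde\psi_t$ be the corresponding cheap maps. By (\ref{lift}), $\psi_t\tilde\psi_t=R_t$ for small $y\ge0$.

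Define $\Theta_t$ to be $R_t$ on the disc and $\psi_t\tilde\psi_t$ outside it. This is a smooth, compactly supported, area preserving isotopy of the plane, so $\Theta_t$ is cheap. Therefore $\Theta_t(\psi_t\tilde\psi_t)^{-1}$, which rotates the disc by $t$ and fixes its complement, is cheap. Take $t=\pi/k$ and raise to the power $k$.
\end{proof}

\begin{lem}\label{rect}
Let $F_1,\dots,F_k\subset\RR^2$ be translates of a rectangle $F$ with sides parallel to the axes, and suppose that their interiors are disjoint. Every permutation of them by translations, extended by the identity, is cheap.
\end{lem}

\begin{proof}
Let $D$ be the unit disc and $c>0$. Choose an increasing diffeomorphism $\phi$ of $\RR$ with $\phi'(x)\ge c\sqrt{1-x^2}$ on $[-1,1]$, and with equality on $[1/4,3/4]$. The map $(x,y)\mapsto(\phi(x),y/\phi'(x))$ sends $D$ into the strip $|y|\le1/c$. It sends the part of $D$ over $[1/4,3/4]$ onto a rectangle which has the full height of the strip. On $D$ it agrees with the time one map of an admissible field: lift the isotopy $(1-t)\id+t\phi$ in the same way and cut off the Hamiltonian.

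Conjugate the half turn of $D$ by this map. After choosing $c$, a dilation and a translation, we obtain a cheap involution $h$ which is supported in the horizontal strip through $F$, and for which $hF$ lies strictly to the left of $F$. In the same way there is a cheap involution $h'$ supported in the vertical strip through $F$, with $h'F$ strictly below $F$.

The two strips meet in $F$. For $w\in F$ the maps $h,h'$ act on $\{w,hw,h'w\}$ as two different transpositions. Outside these triples their supports are disjoint. Hence $(hh')^2$ permutes $F,hF,h'F$ cyclically and fixes everything else.

After a translation we may assume that all $F_i$ are far from these three sets. Slide $F$ to $F_i$, starting to the right, while keeping $hF$ and $h'F$ fixed. Conjugating by this motion shows that the $3$-cycle on $F_i,hF,h'F$ is cheap. These $3$-cycles generate the alternating group on $k+2$ letters, so all even permutations of the $F_i$ are cheap. Finally, every permutation of the $F_i$ is an even permutation of their $2k$ halves.
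\end{proof}

\begin{prop}\label{swap}
The exchange of $[0,1]^d$ and $[0,1]^d+2e_1$ by translations, extended by the identity, is cheap.
\end{prop}

\begin{proof}
By Lemma \ref{rect} we may assume $d\ge3$. Split the coordinates $z=(x_3,\dots,x_d)$ into groups $z_b$, which are conjugate pairs if $d$ is even and single coordinates if $d$ is odd. Let $S_b\subset\RR^d$ be the set where all coordinates of $z_b$ lie in $[0,1]$. Let $\tau_b$ be the translation by $5$ in the first coordinate of $z_b$. Put $\chi=\prod_{i\ge3}\chi_0(x_i)$, where $\chi_0$ is a cutoff equal to $1$ on $[0,1]$ and supported in $(-1,2)$.

Given a cheap planar map, take a field realizing it with error $\eta$ and extend this field with a fixed cutoff. On the invariant set where the cutoff equals $1$, replace the time one map by the exact planar map times the identity. We call the result a \emph{corrected extension}. It may depend on $\eta$, but it is realized with error $O(\eta)$ at the required costs. By (\ref{biinv}) it suffices to express the exchange as a word of bounded length in corrected extensions.

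Let $F_1,F_2$ be the halves of $[0,1]^2$ and $F_3,F_4$ their translates by $2e_1$. Let $\alpha=(1\,3)$ and $\beta=(1\,2)(3\,4)$ act on these rectangles. Their commutator $(1\,3)(2\,4)$ exchanges the two squares. Let $g_\alpha,g_\beta$ be their corrected extensions with cutoff $\chi$. Both are supported in a fixed cube $B=[-R,R]^d$ with $R\ge6$. Both preserve every $S_b$, because $\dot z_b=0$ on $S_b$.

For each $b$ there is a corrected extension $T_b$ whose restriction to $B$ exchanges $B\cap S_b$ and $B\cap\tau_bS_b$ by translations and fixes the rest of $B$. For even $d$, apply Lemma \ref{rect} to two squares in the $z_b$ plane. For odd $d$, apply it to $[-R,R]\times[0,1]$ and $[-R,R]\times[5,6]$ in the $(x_1,z_b)$ plane. In both cases use a cutoff equal to $1$ on $[-R,R]^{d-2}$.

Suppose that $g$ preserves $S_b$ and is supported in $B\setminus\tau_bS_b$. Let $g'$ equal $g$ on $S_b$ and the identity elsewhere. Then
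\[
g\,T_b\,g^{-1}\,T_b^{-1}=g'\circ\tau_b(g')^{-1}\tau_b^{-1}.
\]
If $g$ satisfies the same two assumptions for another group of coordinates, then so does this commutator. Starting from $g_\alpha$, we can therefore take the commutator with each $T_b$ in turn. Put $S=\bigcap_bS_b=\RR^2\times[0,1]^{d-2}$. The resulting map $g_*$ equals $\alpha\times\id$ on $S$, preserves the translates of $S$ by products of distinct $\tau_b$, and fixes everything else.

The map $g_\beta$ equals $\beta\times\id$ on $S$ and is the identity on the other translates. Hence the commutator of $g_*$ and $g_\beta$ is $[\alpha,\beta]\times\id$ on $S$ and the identity elsewhere. This is the required exchange.
\end{proof}

We will use the following form of the proposition. For every sufficiently large integer $M$, the exchange of the cubes of side $1/M$ centred at $0$ and $e_1$ is cheap, with all fields supported in
\begin{equation}\label{domino}
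(-\tfrac12,\tfrac32)\times(-\tfrac12,\tfrac12)^{d-1}.
\end{equation}
To see this, centre the two unit cubes at $0$ and $2e_1$, conjugate by a flow which slides the second one to $Me_1$ along the axis, and dilate by $1/M$.

\subsection{Stretching inside a bounded region}

Let $(x,y)$ be an allowed plane, and recall that $A(x,y,z)=(5x,y/5,z)$.

\begin{prop}\label{fold}
There are a cube $K\supset[-2,2]^d$, a constant $C$ and diffeomorphisms $U_1,U_2,\dots$ of $\RR^d$ such that:
\begin{enumerate}
\item $U_j$ is the time one map of an admissible field supported in $K$ with $c_\infty\le C$.
\item The map $E_j=U_j\cdots U_1A^{-j}$ satisfies $|DE_j|\le C$ and $|D^2E_j|\le C5^j$ on $A^j[-2,2]^d$.
\end{enumerate}
\end{prop}

\begin{proof}
By extension it suffices to treat $d=2$. By dilation it suffices to prove (2) for some small square in place of $[-2,2]^2$.

\emph{The curves.} In the unit square choose smooth embedded arcs $\alpha_1,\alpha_2$, parametrized by $[0,1]$, which join the midpoint of the left side to the midpoint of the right side and of the top side respectively. We require that they meet the boundary only at their ends and bisect the area. Near the ends they are to be unit speed segments perpendicular to the sides. Their images under symmetries of the square join any side to any other side.

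Divide the square into $25$ equal squares. Start from the middle square of the left column and follow one of the two sequences of moves
\[
\texttt{UURDDDLDRRUUUURRDLDDDRUU},\qquad \texttt{UURDDDLDRRRRULLUURDRUULL}
\]
(up, right, down, left). Each visits every small square once. They end in the middle of the right column and of the top row respectively. In each small square place a copy of $\alpha_1$ or $\alpha_2$ which joins the sides of entry and exit, and traverse it in time $1/25$. This gives smooth arcs $\alpha_1^*,\alpha_2^*$ with speed $5$ near their ends. They bisect the unit square, since they bisect each small square.

There is a smooth isotopy $\alpha_{i,\tau}$, $0\le\tau\le1$, from $\alpha_i$ to $\alpha_i^*$ through embedded bisecting arcs, which meet the boundary only at their ends and are perpendicular segments of speed $5^\tau$ near the ends. Indeed, two arcs in a disc which coincide near their ends are related by an isotopy $\phi_\tau$ compactly supported in the interior. To correct the area, straighten $\alpha_i$ by a diffeomorphism of the open square. In these coordinates let $\zeta_b$ be the flow of $f\partial_y$, where $f\ge0$ has compact support and is positive on a sufficiently large rectangle. The area on one side of $\phi_\tau\zeta_b\alpha_i$ has nonzero derivative in $b$ and takes values on both sides of $1/2$. It therefore equals $1/2$ at a unique $b(\tau)$, which is smooth and vanishes at $\tau=0,1$. The speeds are then adjusted by reparametrization.

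Let $\gamma_0:\RR/4\ZZ\to[0,2]^2$ be a closed curve made of four copies of $\alpha_2$. Inductively, $\gamma_j$ consists of pieces $s\mapsto\iota(\alpha_i(25^js-k))$ lying in distinct squares, where $k\in\ZZ$ and $\iota$ is a similarity of ratio $5^{-j}$. Define $\gamma_{j+\tau}$ by replacing each $\alpha_i$ with $\alpha_{i,\tau}$. The pieces join smoothly.

\emph{The strips.} For a regular curve $\gamma$ with left unit normal $\nu$ and signed curvature $\varkappa$, put
\[
F[\gamma](s,y)=\gamma(s)+h\,\nu(s),\qquad\text{where}\quad |\gamma'(s)|\big(h-\varkappa(s)h^2/2\big)=y
\]
and $h$ is the root near $0$. The Jacobian of this map is $|\gamma'|(1-\varkappa h)\,\partial_yh=1$. By compactness there is $r>0$ such that every $F[\alpha_{i,\tau}]$ embeds $[0,1]\times[-2r,2r]$ in the unit square, meeting the boundary only at $s=0,1$. On each piece of $\gamma_{j+\tau}$ the definition gives
\begin{equation}\label{scale}
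F[\gamma_{j+\tau}](s,y)=\iota\big(F[\alpha_{i,\tau}](25^js-k,\pm y)\big),
\end{equation}
where the sign is the orientation of $\iota$. Thus $F_t=F[\gamma_t]$ is an area preserving embedding of the fixed annulus $(\RR/4\ZZ)\times[-2r,2r]$ for every $t\ge0$.

\emph{The field.} The velocity of the moving strip $F[\alpha_{i,\tau}]$ is divergence free, so it has a Hamiltonian $H_{i,\tau}$ on the strip. The difference of its values at the two ends of the arc is the flux through the arc. This is the rate of change of the area on one side, which is zero. Normalize $H_{i,\tau}$ to vanish at both ends. Near either end the velocity is the linear hyperbolic field which stretches the direction of the arc at rate $\log5$. Hence the functions $\pm25^{-j}H_{i,\tau}\circ\iota^{-1}$ fit together to a smooth Hamiltonian for the motion of $F_{j+\tau}$.

Multiply it by an even cutoff in the strip coordinate $y$, equal to $1$ on $[-r,r]$ and supported in $(-2r,2r)$, and extend by zero. By scaling, the Hessian is bounded independently of $j$ and $\tau$. Let $U_{j+1}$ be the map generated during $0\le\tau\le1$. Then (1) holds, and $U_j\cdots U_1F_0=F_j$ for $|y|\le r$.

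Near $s=0$ the map $F_0$ is a rigid motion. After decreasing $r$ and choosing coordinates, it is the identity on $[-r,r]^2$. On $A^j[-r,r]^2$ formula (\ref{scale}) now gives, piece by piece,
\[
E_j(x,y)=F_j(5^{-j}x,5^jy)=\iota\big(F[\alpha_i](5^jx-k,\pm5^jy)\big).
\]
Since $\iota$ has ratio $5^{-j}$, this proves (2).
\end{proof}

\subsection{The construction}

\textbf{Choice of the switches.} For every allowed plane $(x,y)$ and every permutation $\tau$ of $\{0,\dots,4\}$, fix an admissible field supported in
\[
\Omega=(-\tfrac12,\tfrac92)\times(-\tfrac1{10},\tfrac9{10})\times(-\tfrac12,\tfrac12)^{d-2}
\]
whose time one map satisfies, for $r=0,\dots,4$ and all small $w\in\RR^d$,
\begin{equation}\label{switch}
(0,r/5,0)+Aw\longmapsto(\tau(r),0,0)+w .
\end{equation}
To obtain it in the plane, first apply $A^{-1}$ near each of the five points by cutting off a quadratic Hamiltonian. Then slide small neighbourhoods of the points to their destinations. This is possible because the space of configurations of five distinct points in an open rectangle is connected. Finally extend to $\RR^d$.

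\textbf{Choice of the beads.} Fix an integer $M=M(d)$ so large that (\ref{switch}) holds for all $w\in[-\frac1{2M},\frac1{2M}]^d$ and the exchange supported in (\ref{domino}) is available. Let $N=5^m$, $m\ge1$, and $\Lambda=N^{-1}\{0,\dots,N-1\}^d$. The \emph{bead} at a point is the cube of side $1/(MN)$ centred there. From now on the constant $C$ and the cube $K$ depend only on $d$, unless stated otherwise, and may increase from line to line.

\begin{prop}\label{beads}
For every permutation $\pi$ of $\Lambda$ there is an admissible field supported in $K$, with $c_\infty\le Cm$, whose time one map translates the bead at $\lambda$ onto the bead at $\pi(\lambda)$ for every $\lambda\in\Lambda$.
\end{prop}

\begin{proof}
By Lemma \ref{benes} applied to the $d$ coordinates, we may assume that $\pi$ changes only one coordinate $y$. Let $(x,y)$ be an allowed plane. For the moment measure lengths in units of $1/N$, and write $y=\sum_{i<m}y_i5^i$ in base $5$. Applying Lemma \ref{benes} to these digits, for each fixed $(x,z)$, gives
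\[
\pi=(\beta_{m-1}\cdots\beta_0)^{-1}(\alpha_{m-1}\cdots\alpha_0),
\]
where $\alpha_j$ and $\beta_j$ change only the digit $y_j$. For $0\le j\le m$ define the injective map
\[
q_j(x,y,z)=\Big(5^jx+\sum_{i<j}y_i5^{j-1-i},\ \lfloor y/5^j\rfloor,\ z\Big).
\]
In particular $q_0=\id$. For $j<m$ write $q_j(\lambda)=(a,5b+r,z)$ with $r=y_j$. The triple $(a,b,z)$ encodes $x$, $z$ and all the digits other than $y_j$. Hence
\[
Aq_j(\lambda)=(5a,\,b+r/5,\,z),\qquad q_{j+1}(\alpha_j\lambda)=(5a+\tau(r),\,b,\,z),
\]
where the permutation $\tau$ depends only on $j$ and $(a,b,z)$.

The boxes $(5a,b,z)+\Omega$ are disjoint. Run the appropriate switch in all of them at once. Call the resulting field $w_{j+1}$ and its time one map $W_{j+1}$. By (\ref{switch}), $W_{j+1}A$ translates the bead at $q_j(\lambda)$ onto the bead at $q_{j+1}(\alpha_j\lambda)$. Therefore
\[
G_\alpha=W_mA\cdots W_1A
\]
translates the bead at $\lambda$ onto the bead at $q_m(\alpha_{m-1}\cdots\alpha_0\lambda)$. Define $G_\beta$ in the same way. Then $G_\beta^{-1}G_\alpha$ moves the beads as required.

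It remains to generate this map inside $K$. Return to the original units. The field $w_j$ is supported in $A^j(-2,2)^d$, and
\[
|\nabla w_j|\le C,\qquad |w_j|\le C/N\le C5^{-j}.
\]
The map $E_j$ of Proposition \ref{fold} preserves volume, and is symplectic if $d$ is even. So the image of $w_j$ under $E_j$ is admissible and supported in $K$. Its gradient is at most
\[
\big(|D^2E_j|\,|w_j|+|DE_j|\,|\nabla w_j|\big)\,|(DE_j)^{-1}|\le C,
\]
where $\det DE_j=1$ is used to bound the inverse. Its time one map is $\widetilde W_j=E_jW_jE_j^{-1}$. Since $U_j=E_jAE_{j-1}^{-1}$ and $E_0=\id$,
\[
E_mG_\alpha=\widetilde W_mU_m\cdots\widetilde W_1U_1 .
\]
The same holds for $\beta$. Hence $G_\beta^{-1}G_\alpha=(E_mG_\beta)^{-1}(E_mG_\alpha)$ is a product of $4m$ maps, each generated inside $K$ at bounded cost.
\end{proof}

\begin{prop}\label{local}
Let $\sigma$ be an involution of $\RR^d$ which permutes by translations the cubes of side $1/N$ centred at $\Lambda$, moves at most half of them, and fixes all other points. For every $\eta\in(0,1/2)$ it is realized with error $\eta$ by an admissible field supported in $K$ with
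\[
c_\infty\le C\log(N/\eta),\qquad c_p\le C(\log N+p)\quad(1\le p<\infty).
\]
\end{prop}

\begin{proof}
Let $(\lambda_k,\lambda_k')$ be the pairs of centres exchanged by $\sigma$. At least $4/5$ of $\Lambda$ can be covered by disjoint pairs of the form $\{\lambda,\lambda+e_1/N\}$. So there is a permutation $\pi$ of $\Lambda$ with $\pi(\lambda_k')=\pi(\lambda_k)+e_1/N$ for all $k$. Let $G$ be the map given by Proposition \ref{beads}. As its field is supported in $K$, all its costs are at most $Cm$.

Let $S$ exchange the beads at $\pi(\lambda_k)$ and $\pi(\lambda_k')$ for every $k$, and fix all other points. The corresponding copies of the box (\ref{domino}), dilated by $1/N$, are disjoint, and there are at most $N^d$ of them. Running the same field in all of them realizes $S$ with error $\eta/M^d$, with $c_\infty\le C\log(1/\eta)$ and $c_p\le Cp$.

The map $G^{-1}SG$ exchanges the beads at $\lambda_k$ and $\lambda_k'$ by translations and fixes all other points. A cube of side $1/N$ is tiled by $M^d$ translates of its bead. Hence $\sigma$ is the product of $M^d$ conjugates of $G^{-1}SG$ by translations. The result follows from (\ref{biinv}).
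\end{proof}

\subsection{Statement and proof of the theorems}

\begin{thm}\label{main}
Let $d\ge2$, $n\ge2$ and $0<\eta<1/2$. Every $n$-permutation of $\TT^d$ agrees, outside a set of measure at most $\eta$, with the time one map of a smooth divergence free field $v$ such that
\[
\int_0^1\|\nabla v\|_{L^\infty}dt\le C_d\log\frac n\eta,\qquad
\int_0^1\|\nabla v\|_{L^p}\,dt\le C_d(\log n+p)\quad(1\le p<\infty).
\]
The field has mean zero at all times, and it is Hamiltonian if $d$ is even.
\end{thm}

\begin{proof}
Let $L=L(d)$ be a large integer. Regard the given map as an $Ln$-permutation, and group the small cubes into $L^d$ blocks of side $1/L$.

Consider first an involution supported in two adjacent blocks. Choose $N=5^m$ with $4n\le N<20n$. After a translation and a dilation of ratio $N/(Ln)<20/L$, Proposition \ref{local} applies. For large $L$ the dilated copy of $K$ embeds in $\TT^d$, so we obtain a field on the torus with the stated bounds. It has mean zero, as does every compactly supported divergence free field on $\RR^d$.

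This covers, in particular, the exchange of two adjacent blocks. An involution supported in two arbitrary blocks is conjugate to one supported in two adjacent blocks, by a product of at most $dL$ such exchanges. Every involution is a product of at most $L^{2d}$ involutions supported in two blocks, and every permutation is a product of two involutions. The total number of factors depends only on $d$, so (\ref{biinv}) completes the proof.
\end{proof}

\begin{thm}\label{exact}
Let $d\ge2$, $n\ge2$ and $1<p<\infty$. Every $n$-permutation $\sigma$ is, almost everywhere, the time one map of a divergence free field $v$ with
\[
\|v\|_{L^\infty([0,1];W^{1,p})}\le C_d(\log n+p).
\]
The field is Hamiltonian if $d$ is even.
\end{thm}

\begin{proof}
Let $v^k$ be the fields of Theorem \ref{main} with errors $\eta_k\to0$, and let $X^k_t$ be their flows. The bound on $c_p$ does not depend on $\eta$. After reparametrizing time and using Poincar\'e's inequality, all $v^k$ satisfy the stated bound. Pass to a weak$^*$ limit $v$ along a subsequence. It satisfies the same bound, is divergence free, and is Hamiltonian if $d$ is even.

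For continuous $f$ put $\rho^k_t=f\circ(X^k_t)^{-1}$. These functions are uniformly bounded and solve the continuity equation for $v^k$, so they are weakly equicontinuous in $t$. A subsequence converges weak$^*$ in $L^\infty$, uniformly in $t$, to some $\rho_t$. We have $\rho_0=f$ and $\rho_1=f\circ\sigma^{-1}$. Bounded subsets of $W^{1,p}$ are precompact in $L^1$, so $(\rho^k-\rho)v^k\to0$ in distributions. Also $\rho v^k\to\rho v$. Hence $\rho$ solves the continuity equation for $v$.

By Theorem \ref{DL}, the flow of $v$ satisfies $f\circ\sigma^{-1}\circ X_1=f$ almost everywhere. Applying this to countably many $f$ which separate points gives $X_1=\sigma$.
\end{proof}

Now let $\mathcal M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $\mu$. In the symplectic case we take a metric compatible with the symplectic form. A probability measure on $\mathcal M\times\mathcal M$ is \emph{doubly stochastic} if both its marginals are $\mu$. An example is $(\id,S)_*\mu$ for a measure preserving map $S$. Write $\mathcal W_1$ for the Wasserstein distance.

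\begin{thm}\label{manifold}
There is $C=C(\mathcal M)$ with the following property. For every doubly stochastic measure $\gamma$ and every $\epsilon\in(0,1/2)$ there is a smooth divergence free field $v$, with time one map $X$, such that
\[
\mathcal W_1\big((\id,X)_*\mu,\gamma\big)\le\epsilon,\qquad \int_0^1\|v\|_{C^1}dt\le C\log\frac1\epsilon .
\]
If $\mathcal M$ is symplectic, $v$ can be chosen Hamiltonian.
\end{thm}

\begin{proof}
Take a chart in which the volume form, or the symplectic form, is a constant multiple of the standard one. Dilate it so that it contains $K$. In this chart put $Q_i=[0,\frac1{10}]^d+\frac i5e_1$ for $i=0,1,2$.

Compactly supported flows of the required kind act transitively on each of the connected open sets $\mathcal M\setminus Q_1$ and $\mathcal M\setminus Q_2$. By compactness there are finitely many time one maps $g_a$ such that the sets $g_aQ_0$ cover $\mathcal M$, and each $g_a$ fixes one of $Q_1,Q_2$ pointwise. Partition $\mathcal M$ into the \emph{pieces} $Q_1$, $Q_2$ and
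\[
V_a=g_aQ_0\setminus\Big(Q_1\cup Q_2\cup\bigcup_{b<a}g_bQ_0\Big).
\]
For $N=5^m$ consider the grid of Proposition \ref{local}. A \emph{cell} is a grid cube contained in $Q_1$ or $Q_2$, or a set $g_aq\subset V_a$ with $q$ a grid cube. We identify cells with one another by the $g_a$ and translations. They have a common measure $\omega\le CN^{-d}$ and diameter at most $C/N$, and they cover all but measure $C/N$ of $\mathcal M$.

Every permutation of the cells is realized with error $\epsilon$ at cost $C\log(N/\epsilon)$. Indeed, Proposition \ref{local} gives this for involutions of the grid cubes in $Q_0\cup Q_1\cup Q_2$. Conjugating by $g_a$, we can exchange all cells of $V_a$ with cells of the cube fixed by $g_a$. Using also the exchange of $Q_1$ and $Q_2$, we can bring the cells of any two pieces into $Q_1\cup Q_2$ in at most three steps. By conjugation we obtain all involutions supported in two pieces. Every permutation of the cells is a product of a bounded number of these.

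Choose $N$ of order $\epsilon^{-3}$. Group the cells into at most $C\epsilon^{-d}$ clusters of diameter at most $C\epsilon$. For each pair of clusters $P,P'$, send $\lfloor\gamma(P\times P')/\omega\rfloor$ cells of $P$ to cells of $P'$. This can be done injectively because both marginals of $\gamma$ are $\mu$. Complete the assignment to a permutation $\sigma$. The mass of $\gamma$ not accounted for is at most $C/N+C\epsilon^{-2d}\omega\le C\epsilon$, so $\mathcal W_1((\id,\sigma)_*\mu,\gamma)\le C\epsilon$. Realize $\sigma$ with error $\epsilon$, and finally replace $\epsilon$ by a small constant multiple of it.
\end{proof}

\subsection{Proof of optimality}

\begin{prop}\label{lower}
For every $n\ge2$ there is an $n$-permutation $\sigma$ with the following property. Every divergence free field which realizes $\sigma$ with error $\eta\in(0,1/8]$ satisfies
\[
c_\infty\ge\log\frac n{24\eta},\qquad C_{d,p}\,c_p\ge\tfrac14\log\frac n3-\log2\quad(1<p<\infty).
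\]
In Theorem \ref{manifold}, the measure $\gamma=\mu\times\mu$ requires cost at least $\log(1/\epsilon)-C(\mathcal M)$.
\end{prop}

\begin{proof}
Let $\sigma$ translate the layers $k/n<x_1<(k+1)/n$ with odd $k\in\{0,\dots,n-1\}$ by $(\lfloor n/2\rfloor/n)e_2$, and fix the other layers. For $0<h\le1/n$, the set of $x$ with
\[
\dist\big(\sigma(x+he_1),\sigma(x)\big)\ge1/3
\]
has measure at least $(n-1)h\ge nh/2$. The corresponding set for the time one map $X$ therefore has measure at least $nh/2-2\eta$.

For $h=8\eta/n$ this set is nonempty. By Gr\"onwall's inequality $X$ is $e^{c_\infty}$-Lipschitz, so $e^{c_\infty}h\ge1/3$. For $h=1/n$ the set has measure at least $1/4$, and (\ref{CDL}) gives the second bound.

For the last statement, suppose that $X$ is generated at cost $T$. The distance from $(x,y)$ to the graph of $X$ is a $1$-Lipschitz function which vanishes on the graph and is at least $\dist(y,X(x))/(1+e^T)$. Its integral against $\mu\times\mu$ is at least $e^{-T}/C$. Hence $\epsilon\ge e^{-T}/C$.
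\end{proof}

\section{Concluding remarks}

Theorem \ref{main} can be read as a factorization result. Let $0<a\le1$, and cut the time interval into pieces of cost at most $\log(1+a)$. Then every $n$-permutation agrees, outside a set of measure $\eta$, with a composition of $O(a^{-1}\log(n/\eta))$ volume preserving diffeomorphisms, each of which is $(1+a)$-bi-Lipschitz.

For H\"older targets Theorem \ref{manifold} gives strong approximation. If $S$ is measure preserving and H\"older continuous, then $(x,y)\mapsto\dist(S(x),y)$ is H\"older continuous and vanishes on the graph of $S$. Hence $S$ is approximated in $L^1$ to accuracy $\epsilon$ at cost $O(\log(1/\epsilon))$, with a constant depending on the H\"older exponent and norm. Here $S$ need not be invertible or homotopic to the identity.

We end with an open question. The second derivatives of our switches are of order $n$, so the construction does not respect a bound on higher derivatives of the velocity. Fix $\eta>0$. Can every $n$-permutation be realized with error $\eta$ in time $O(\log n)$ by a divergence free field satisfying $\|v(t,\cdot)\|_{C^2}\le1$ for all $t$?

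\end{document}
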